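# Koszul algebras with irrational Hilbert series and intermediate growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture of Polishchuk and Positselski that every Koszul algebra has a rational Hilbert series. The counterexamples exist over every field and are monoid algebras of finite idempotent quadratic sets. Modulo rational functions, we determine all Hilbert series of Koszul algebras of this kind: they are exactly the integer series computable in linear space. We also construct Koszul algebras of intermediate growth, of non-integer Gelfand–Kirillov dimension, and of transcendental exponential growth rate.

## 1. Introduction

Let $A=\bigoplus_{n\ge0}A_n$ be a graded algebra over a field $k$, with $A_0=k$ and all $A_n$ finite-dimensional. Its Hilbert series is $h_A(t)=\sum_n(\dim A_n)t^n$. The algebra is *Koszul* if $\operatorname{Tor}^A_i(k,k)$ is concentrated in degree $i$ for every $i$. Koszul algebras are generated by $A_1$ and have quadratic relations.

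A finite *quadratic set* is a finite set $X$ with a map $r:X^2\to X^2$. It defines the monoid algebra
$$\mathcal A(k,X,r)=k\langle X\rangle/(xy-r(xy):x,y\in X),$$
whose Hilbert series does not depend on $k$. The set is *idempotent* if $r^2=r$, and *braided* if $r$ satisfies the braid relation.

Gateva-Ivanova and Majid [GM] prove that left nondegenerate idempotent braided sets give PBW algebras, which are in particular Koszul. They also study the growth of $\mathcal A(k,X,r)$ for idempotent quadratic sets that need not be braided, assuming the PBW property. A PBW algebra has a basis indexed by the paths in a finite graph. Hence its Hilbert series is rational, and its growth is either exponential or polynomial of integer degree [Uf]. The same holds for all finite idempotent braided sets, by Lebed's normal forms [Le].

The basic question is how much of this follows from the Koszul property alone.

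**Conjecture** (Polishchuk–Positselski [PP, Ch. 7, Conjecture 1]). *The Hilbert series of every Koszul algebra is rational.*

### Previous results

The conjecture is classical for PBW algebras, commutative algebras and algebras of finite global dimension. It is also known for Hecke $R$-matrix algebras [Da], algebras with a Koszul filtration [Pi1], and algebras of Gelfand–Kirillov dimension one [Pi2]. Polishchuk and Positselski proved that Koszul algebras with a given number of generators have only finitely many Hilbert series [PP]. The conjecture is recorded as open in [La], together with an extension suggested by Khoroshkin and Piontkovski [KP]: the generating series of a finitely generated Koszul operad should be differentially algebraic.

Without the Koszul condition, there are finitely presented graded algebras with irrational Hilbert series [Sh, An], quadratic algebras of intermediate growth [Ko, IS], and finitely presented semigroups of non-integer Gelfand–Kirillov dimension [BI]. To my knowledge, none of these phenomena was known for a Koszul algebra. Each of them contradicts the conjecture.

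### New results

Call $(X,r)$ a *Koszul set* if it is a finite idempotent quadratic set and $\mathcal A(k,X,r)$ is Koszul for every field $k$.

**Theorem A.** *For $f(t)=\sum a_nt^n\in\mathbb Z[[t]]$, the following are equivalent.*

1. *$f$ differs by a rational function from the Hilbert series of a Koszul set.*
2. *$f$ differs by a rational function from the Hilbert series of a finite quadratic set.*
3. *A deterministic Turing machine computes $a_n$ in binary from $n$ using $O(n)$ tape cells, output included.*

Thus, modulo rational functions, the Koszul property places no restriction on the Hilbert series of a quadratic set. For example, $a_n$ may be the Catalan numbers, the partition numbers, or the indicator function of the primes.

**Theorem B.** *Each of the following occurs for the algebra $A$ of a Koszul set.*

1. *$A$ has polynomial growth, and $h_A(t)-\sum_{j\ge0}t^{2^j}$ is rational. In particular, $h_A$ satisfies no algebraic differential equation.*
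2. *The growth rate $\lim_n(\dim A_n)^{1/n}$ is a transcendental number.*
3. *$\operatorname{GKdim}A=N+\alpha$. Here $\alpha$ is any prescribed rational number in $(0,1)$, or $\log2/\log3$, and $N$ is any integer that is sufficiently large in terms of $\alpha$.*
4. *$A$ has intermediate growth, with $\log\dim A_n\sim\pi\sqrt{2n/3}$.*

**Corollary C.** *In characteristic zero there is a Koszul symmetric operad, generated by finitely many binary operations, whose exponential generating series is not differentially algebraic.*

The constructions are explicit, but the generating sets are large and the algebras have zero divisors. By the normal form theorem cited above, these Koszul sets cannot be braided.

### Method

Simulating a machine by semigroup relations is an old technique; see [Sa]. The difficulty here is the Euler characteristic. If a bounded complex has terms whose dimensions form rational series, then irregular homology in degree zero must be balanced by higher homology. That higher homology obstructs the Koszul property.

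We cancel it using an infinite two-periodic complex (§3), a version of the Eilenberg swindle for splitting idempotents. The periodicity is stored in a finite-dimensional algebra of infinite global dimension, which becomes the degree-zero part of a tensor algebra (§4). Replacing that degree-zero part by $k$ then gives a Koszul algebra (§2).

Unadorned tensor products are over $k$.

## 2. Koszul algebras from bimodules

The first lemma is proved by a change-of-rings induction of the kind used in [PP, Ch. 2].

**Lemma 2.1.** *Let $E$ be a finite-dimensional algebra and $M$ a finite-dimensional $E$-bimodule. Write $M^n$ for its $n$-th tensor power over $E$. If $\operatorname{Tor}_i^E(M,M^n)=0$ for all $i,n\ge1$, then*
$$A=k\oplus M\oplus M^2\oplus\cdots$$
*is Koszul.*

*Proof.* Let $T=E\oplus M\oplus M^2\oplus\cdots$. Then $A\subseteq T$, and the augmentation ideal of $A$ is $A_+=M\otimes_ET$.

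Choose a free resolution $F_\bullet\to M$ of right $E$-modules, placed in internal degree $1$. By hypothesis, $F_\bullet\otimes_ET$ is a resolution of $A_+$. Each of its terms is a sum of copies of $T$ with degrees raised by one.

The bar complex shows that $\operatorname{Tor}^A_q(k,k)$ lies in degrees $\ge q$. We prove by induction that it lies in degrees $\le q$. This is clear for $q=0$. Assume it for all $q\le m$.

The right $A$-module $T/A=E/k$ is trivial and lies in degree zero. The exact sequence $0\to A\to T\to E/k\to0$ therefore shows that $\operatorname{Tor}_q^A(T,k)$ lies in degrees $\le q$ for $q\le m$. The spectral sequence
$$\operatorname{Tor}_q^A(F_p\otimes_ET,k)\ \Longrightarrow\ \operatorname{Tor}_{p+q}^A(A_+,k)$$
now shows that $\operatorname{Tor}_{m+1}^A(k,k)=\operatorname{Tor}_m^A(A_+,k)$ lies in degrees $\le m+1$. ∎

The second example in [GM, §3] has this form, with $E=k[\mathbb Z/3]$ and $M$ the regular bimodule twisted on one side by inversion. We will need algebras $E$ of infinite global dimension.

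Call an algebra *based* if it has a specified finite basis in which the product of two basis elements is a basis element or zero. The unit need not be a basis element. Define based modules and bimodules in the same way. All multiplication tables in this paper are independent of $k$.

A tensor product of based bimodules over a based algebra is again based, with a table independent of $k$. Indeed, each nontrivial relation $be\otimes b'=b\otimes eb'$ either identifies two basis tensors or kills one.

Call a sequence of composable bimodules *Tor-independent* if its derived tensor product has no homology in positive degrees.

A *network* is a finite quiver with a based algebra $E_v$ at each vertex $v$ and a based $E_v$–$E_{v'}$-bimodule on each arrow $v\to v'$. It is *admissible* if, over every field, the sequence of bimodules along every path is Tor-independent. Write $N_\pi$ for the ordinary tensor product along a path $\pi$.

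**Proposition 2.2.** *Every admissible network gives a Koszul set whose algebra satisfies*
$$\dim A_n=1+\sum_{|\pi|=n}\dim N_\pi\qquad(n\ge1).$$

*Proof.* Add an isolated vertex with algebra $k$ and one loop with one-dimensional bimodule $kz$. Let $E$ be the product of the vertex algebras and $M$ the direct sum of the arrow bimodules. Admissibility says that every derived tensor power of $M$ is concentrated in homological degree zero. So Lemma 2.1 gives a Koszul algebra with
$$A_n=kz^n\oplus\bigoplus_{|\pi|=n}N_\pi,$$
where $\pi$ runs over paths of the original network.

Let $X_n$ consist of the elements $z^n+b$, where $b$ is zero or a basis element of one of these $N_\pi$. Then $X_n$ is a basis of $A_n$. Moreover $X_nX_m\subseteq X_{n+m}$, because $(z^n+b)(z^m+b')=z^{n+m}+bb'$.

Put $X=X_1$. Since $A$ is quadratic, its relations are generated by the differences of words of length two with the same image in $X_2$. Choose one element in each nonempty fibre of $X\times X\to X_2$, and let $r$ send the whole fibre to that element. Then $r^2=r$ and $A=\mathcal A(k,X,r)$. The pair $(X,r)$ is independent of $k$. ∎

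## 3. The outcome of a computation as a Tor group

A *computation* consists of a finite set $\Omega$, a map $\tau:\Omega\to\Omega$, two distinct fixed points $+$ and $-$, and a starting point $s\notin\{+,-\}$. We require every $\tau$-orbit to reach $+$ or $-$. The computation *accepts* if the orbit of $s$ reaches $+$.

### A relative complex

Let $Z$ be the graph on $\Omega$ with an edge $u\to\tau u$ for every $u\ne\pm$. It is the disjoint union of two trees $Z_+$ and $Z_-$, with roots $+$ and $-$.

Obtain $Z'$ from $Z$ by adding a new vertex $s_0$ and an edge $s_0\to s$, and put $\tau s_0=s$. Write $Z'_+,Z'_-$ for its two trees.

Triangulate $\Pi=Z\times Z'$ in the standard way. The ordered simplices with first vertex $(u,v)$ are:

- the vertex itself;
- the edges from it to $(\tau u,v)$, to $(u,\tau v)$, and to $(\tau u,\tau v)$;
- the triangles $\big((u,v),(\tau u,v),(\tau u,\tau v)\big)$ and $\big((u,v),(u,\tau v),(\tau u,\tau v)\big)$.

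A simplex is omitted if its description applies $\tau$ to a root. The diagonal copy $\Delta$ of $Z$ is a subcomplex of $\Pi$.

In the rest of this section, $a$ is a sign and $b$ is the opposite sign. Put
$$K_a=\Delta\ \cup\ (Z\times\{s_0\})\ \cup\ (\{b\}\times Z').$$
Let $Y_a$ be the space of relative simplicial chains of $(\Pi,K_a)$, together with its individual face maps $d_i$. Its basis consists of the simplices outside $K_a$, and a face lying in $K_a$ is zero. Homology is taken with respect to $\sum(-1)^id_i$.

We distinguish two basis elements of $Y_a$:
$$y_a=\text{the vertex }(a,b),\qquad \gamma_a=\text{the edge }(s,s_0)\to(s,s).$$
Both faces of $\gamma_a$ are zero.

**Lemma 3.1.** *If $s\in Z_a$, then the classes of $y_a$ and $\gamma_a$ form a basis of $H_*(Y_a)$. If $s\in Z_b$, then $H_*(Y_a)=0$.*

*Proof.* The four components $Z_c\times Z'_{c'}$ of $\Pi$ are contractible. Note that $\Delta$ and $Z\times\{s_0\}$ are disjoint.

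Consider first a component $Z_b\times Z'_{c'}$. Its intersection with $K_a$ consists of the tree $\{b\}\times Z'_{c'}$ and at most two further trees, namely the diagonal of $Z_b$ and $Z_b\times\{s_0\}$. These further trees are disjoint, and each is attached to the first at one vertex. So the intersection is a tree, and the component contributes no relative homology.

In the other two components, $K_a$ consists of just two disjoint trees: the diagonal of $Z_a$, and $Z_a\times\{s_0\}$.

If $s\in Z_b$, each of these components contains one of the trees, and the relative homology vanishes.

If $s\in Z_a$, both trees lie in $Z_a\times Z'_a$, and $\gamma_a$ joins them. This component contributes exactly $k\gamma_a$. The component $Z_a\times Z'_b$ misses $K_a$ and contributes exactly $ky_a$. ∎

### Cancelling the first homology

Define $\widehat Y_a=Y_a\oplus k\varepsilon_a$, where $\varepsilon_a$ is a new edge with $d_0\varepsilon_a=y_a$ and $d_1\varepsilon_a=0$. Define
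$$\varphi:\widehat Y_a\longrightarrow Y_b\subset\widehat Y_b,\qquad \varphi(\varepsilon_a)=\gamma_b,\quad \varphi(Y_a)=0.$$
This map commutes with all face maps, and $\varphi^2=0$. We obtain a first-quadrant double complex
$$Y_+\xleftarrow{\ \varphi\ }\widehat Y_-\xleftarrow{\ \varphi\ }\widehat Y_+\xleftarrow{\ \varphi\ }\widehat Y_-\xleftarrow{\ \varphi\ }\cdots.\tag{1}$$

**Lemma 3.2.** *The total complex of (1) has no homology in positive degrees. Its $H_0$ is $k$ if the computation accepts, and $0$ otherwise.*

*Proof.* Apply Lemma 3.1 and the long exact sequence of $Y_a\subset\widehat Y_a$.

If $s\in Z_a$, the new edge kills $y_a$. Then $H_*(\widehat Y_a)=k\gamma_a$, and $\varphi$ is zero on this class.

If $s\in Z_b$, then $H_*(\widehat Y_a)$ is one-dimensional, generated by a cycle $\varepsilon_a+c$ with $c\in Y_a$. The map $\varphi$ sends this cycle to $\gamma_b$, which generates $H_1(Y_b)=H_1(\widehat Y_b)$.

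Hence the first homology groups of the terms of (1) form the sequence
$$k\xleftarrow{\cong}k\xleftarrow{0}k\xleftarrow{\cong}k\xleftarrow{0}\cdots\qquad\text{if }s\in Z_+,$$
$$0\leftarrow k\xleftarrow{\cong}k\xleftarrow{0}k\xleftarrow{\cong}\cdots\qquad\text{if }s\in Z_-.$$
Both sequences are exact at every term. The only other homology of any term of (1) is $H_0(Y_+)$, which is $k$ if $s\in Z_+$ and zero otherwise. The spectral sequence of the double complex gives the result. ∎

### A finite description of (1)

Let $D$ be the path algebra of the quiver $0\leftarrow1\rightleftarrows2$ modulo all paths of length two. Paths compose from left to right. The simple left module $S_0$ at vertex $0$ has the projective resolution
$$0\leftarrow S_0\leftarrow De_0\leftarrow De_1\leftarrow De_2\leftarrow De_1\leftarrow De_2\leftarrow\cdots,$$
in which the maps between projectives are right multiplications by arrows.

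Let $G$ be the algebra with basis the increasing injections $[i]\to[j]$ for $0\le i\le j\le2$, multiplied by composition. Here $[j]=\{0,\dots,j\}$. A right $G$-module is a triple of vector spaces with face maps, such as $Y_a$.

The constant functor $[j]\mapsto k$ is a left $G$-module $\underline k$. It has the projective resolution
$$0\leftarrow\underline k\leftarrow G1_{[0]}\leftarrow G1_{[1]}\leftarrow G1_{[2]}\leftarrow0,$$
whose value at $[j]$ is the augmented chain complex of the $j$-simplex.

Put
$$\Lambda=D\otimes G,\qquad S=S_0\otimes\underline k,\qquad F=Y_+\oplus\widehat Y_-\oplus\widehat Y_+.$$
Place the three summands of $F$ at the vertices $0,1,2$, and let all three arrows act by $\varphi$. Then $F$ is a based right $\Lambda$-module and $S$ is a based left $\Lambda$-module. Neither $\Lambda$ nor $S$ depends on the computation.

The tensor product of the two resolutions is a projective resolution of $S$. Applying $F\otimes_\Lambda-$ to it gives the total complex of (1). Therefore
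$$\operatorname{Tor}_i^\Lambda(F,S)=\begin{cases}k&\text{if }i=0\text{ and the computation accepts},\\0&\text{otherwise.}\end{cases}\tag{2}$$

## 4. Recognizing a language by bimodules

Let $\Sigma$ be a finite alphabet, $\Sigma^*$ the set of words, and $\Sigma^+$ the set of nonempty words. Given $E$-bimodules $M_\sigma$ for $\sigma\in\Sigma$ and a word $w=\sigma_1\cdots\sigma_n$, write
$$M_w=M_{\sigma_1}\otimes_E\cdots\otimes_EM_{\sigma_n}.$$
For the empty word, $M_w=E$.

**Theorem 4.1.** *Let $\mathcal L\subseteq\Sigma^+$ be decidable in deterministic linear space. There are a based algebra $E$, a based right module $L$, a based left module $R$, and based bimodules $M_\sigma$ with the following properties over every field.*

- **(a)** *Every sequence $M_{\sigma_1},\dots,M_{\sigma_n}$ with $n\ge0$ is Tor-independent. It remains so if $L$ is added at the beginning, or $R$ at the end, or both.*
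- **(b)** *The space $L\otimes_EM_w\otimes_ER$ has dimension $1$ if $w\in\mathcal L$, and is zero otherwise.*
- **(c)** *If $\delta(w)$ is any one of $\dim M_w$, $\dim(L\otimes_EM_w)$, $\dim(M_w\otimes_ER)$, then $\sum_w\delta(w)t^{|w|}$ is rational.*
- **(d)** *If $\mathcal L$ is decidable in deterministic logarithmic space, the data can be chosen so that these three dimensions are polynomially bounded in $|w|$.*

The proof has five steps.

### Step 1. Regular families of computations

A *regular family* is a collection of sets $U_w\subseteq\Gamma^{|w|}$, for $w\in\Sigma^+$ and a fixed finite alphabet $\Gamma$, such that the pairs $(w,u)$ with $u\in U_w$ form a regular language over $\Sigma\times\Gamma$. A family of maps is *regular* if its graphs form a regular family.

Regular families are closed under finite products, finite disjoint unions, Boolean operations and projections. Consequently, a set or map defined by a first-order formula from regular data is regular. This is the usual closure principle for automatic structures [KN].

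The language $\mathcal L$ is accepted by a deterministic linear bounded automaton. Let $\Xi_w$ be the set of its configurations on a tape of length $|w|$. Encode these as words of length $|w|$ recording the tape contents, head position and state.

In the logarithmic-space case, use instead a deterministic two-way finite automaton with finitely many heads. Such automata accept exactly the logarithmic-space languages [Ha]. A configuration now records only the state and head positions, so $|\Xi_w|$ is polynomially bounded.

In both cases, the family $\Xi$, the initial configuration, the accepting configurations and the one-step map are regular. We let the one-step map fix halting configurations.

Some configurations may run forever, so we add a clock. Order $\Xi_w$ lexicographically. This order is regular, and hence so is its successor map. Put
$$\Omega_w=(\Xi_w\times\Xi_w)\sqcup\{+,-\}.$$
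Let $\tau$ fix $+$ and $-$, and define
$$\tau(c,c')=\begin{cases}+&\text{if }c\text{ is accepting},\\-&\text{if }c\text{ is not accepting and }c'\text{ is last},\\(\operatorname{step}(c),\operatorname{successor}(c'))&\text{otherwise.}\end{cases}$$
Let $s$ be the pair consisting of the initial configuration and the first element of $\Xi_w$.

Every orbit now terminates. An accepting run reaches its first accepting configuration in fewer than $|\Xi_w|$ steps, so the clock does not interrupt it. Thus $(\Omega_w,\tau,s)$ is a computation, and it accepts exactly when $w\in\mathcal L$.

### Step 2. A finite monoid

Let $F_w$ be the $\Lambda$-module attached to this computation in §3. Let $U_w$ be its basis together with a symbol $0_w$.

Let $Q$ be the finite monoid consisting of the basis of $\Lambda$, a zero element $\theta$, and a new identity $1$. It acts on $U_w$ from the right, with vanishing products recorded as $0_w$.

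The family $U$ and the action of each $q\in Q$ are regular. Indeed, a simplex of $\Pi$ is specified by its first vertex and one of six types. Its faces, its membership in $K_a$, and the elements $y_a,\gamma_a$ are all defined using $\tau$, equality, and the points $s,s_0,+,-$. Only three further elements, $\varepsilon_+,\varepsilon_-,0_w$, are added.

Let $C=kQ$ be the monoid algebra, in which $\theta$ is a nonzero basis element. The element $\theta$ is a central idempotent, and $C/k\theta$ is $\Lambda$ with a new unit adjoined. Hence $C\cong k\times k\times\Lambda$.

Regard $S$ as a based $C$-module through the projection to $\Lambda$. The $\Lambda$-component of the right $C$-module $kU_w$ is $kU_w/k0_w=F_w$. By (2),
$$\operatorname{Tor}_i^C(kU_w,S)=\begin{cases}k&\text{if }i=0\text{ and }w\in\mathcal L,\\0&\text{otherwise.}\end{cases}\tag{3}$$
For the empty word set $U_w=\varnothing$. Then (3) holds for all $w\in\Sigma^*$.

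### Step 3. An equivariant automaton

**Lemma 4.2.** *There is a finite directed graph $\mathcal G$, with edges labelled by $\Sigma$, on which $Q$ acts from the right by label-preserving graph endomorphisms. It has a $Q$-fixed vertex $o$ and a $Q$-stable set of vertices $\Phi$ such that:*

1. *for every $w\in\Sigma^*$, the $Q$-set of paths from $o$ to $\Phi$ with label $w$ is isomorphic to $U_w$;*
2. *every vertex lies on a path from $o$ to $\Phi$.*

*Proof.* Suppose $U_w\subseteq\Gamma^{|w|}$. Put $V=\Sigma\times\Gamma^Q$, with the right action
$$(\sigma,f)\cdot q=\big(\sigma,\ q'\mapsto f(qq')\big).$$
Encode $u\in U_w$ by the word over $V$ whose $i$-th letter is
$$\big(w_i,\ q\mapsto(uq)_i\big).$$
Taking $q=1$ shows that the encoding is injective. It is equivariant for the letterwise action of $Q$ on $V^*$. The set $\mathcal U$ of all codes is a regular language, because each of the finitely many maps $u\mapsto uq$ is regular.

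For $v\in V^*$, let $v^{-1}\mathcal U=\{v':vv'\in\mathcal U\}$. Define
$$v\sim v'\iff(vq)^{-1}\mathcal U=(v'q)^{-1}\mathcal U\ \text{ for every }q\in Q.$$
By the Myhill–Nerode theorem there are finitely many classes. The relation is preserved by appending a letter and by the action of $Q$. Whether $v$ lies in $\mathcal U$, or is a prefix of a word in $\mathcal U$, depends only on its class $[v]$.

Take as vertices the classes of prefixes of words in $\mathcal U$. Whenever $\beta\in V$ and $v\beta$ is such a prefix, draw an edge $([v],\beta)$ from $[v]$ to $[v\beta]$. Label it by the $\Sigma$-component of $\beta$. Since $\mathcal U$ is $Q$-stable, the formulas
$$[v]q=[vq],\qquad([v],\beta)q=([vq],\beta q)$$
define an action on this graph.

Let $o$ be the class of the empty word, and $\Phi$ the set of classes of words in $\mathcal U$. Paths from $o$ correspond bijectively and equivariantly to prefixes of words in $\mathcal U$. Both assertions follow. ∎

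### Step 4. Bimodules that build paths

Let $J$ be the algebra with basis the pairs $(p,q)$, where $p$ is a vertex of $\mathcal G$ and $q\in Q$, and with product
$$(p,q)(p',q')=\begin{cases}(p,qq')&\text{if }p'=pq,\\0&\text{otherwise.}\end{cases}$$
Its unit is the sum of the orthogonal idempotents $1_p=(p,1)$.

For $\sigma\in\Sigma$, let $P_\sigma$ have as basis the triples $(p,q,e)$, where $e$ is an edge labelled $\sigma$ starting at $pq$. Make it a $J$-bimodule by
$$(p',q')(p,q,e)=(p',q'q,e)\quad\text{if }p=p'q',$$
$$(p,q,e)(p',q')=(p,qq',eq')\quad\text{if }e\text{ ends at }p',$$
with all other products zero. As a left module,
$$P_\sigma\cong\bigoplus_{e\text{ labelled }\sigma}J1_{\operatorname{start}(e)},$$
so it is projective. For a right $J$-module $N$ it follows that
$$N\otimes_JP_\sigma=\bigoplus_eN1_{\operatorname{start}(e)}\otimes e.$$
If $e$ goes from $p$ to $p'$, the right action on this summand is
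$$(n\otimes e)(p',q)=n(p,q)\otimes eq.\tag{4}$$

Let $I$ be the one-dimensional right $J$-module on which each $(o,q)$ acts as $1$ and all other basis elements act as zero. This is a module because $o$ is fixed.

Let
$$O=\bigoplus_{p\in\Phi}J1_p=\operatorname{span}\{(p,q):pq\in\Phi\}.$$
This is a projective left $J$-module. Since $\Phi$ is stable, the formula $(p,q)q'=(p,qq')$ makes it a $J$–$C$-bimodule.

Write $P_w$ for the tensor product of the $P_\sigma$ over $J$ along $w$. Induction on $|w|$ using (4) gives these descriptions:

- $P_w$ has as basis the triples $(p,q,\pi)$, where $\pi$ is a path labelled $w$ starting at $pq$.
- $P_w\otimes_JO$ has as basis those triples for which $\pi$ ends in $\Phi$.
- $I\otimes_JP_w$ has as basis the paths $\pi$ labelled $w$ starting at $o$. The element $(p,q)$ sends $\pi$ to $\pi q$ if $\pi$ ends at $p$, and to zero otherwise.

Tensoring the last module with $O$ selects the paths ending in $\Phi$ and retains their $Q$-action. By Lemma 4.2,
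$$I\otimes_JP_w\otimes_JO\cong kU_w\quad\text{as right }C\text{-modules}.\tag{5}$$

### Step 5. Moving $S$ to the left end

By (3) and (5), the full sequence $I,P_{\sigma_1},\dots,P_{\sigma_n},O,S$ is Tor-independent and detects $\mathcal L$. However, it need not remain Tor-independent when $I$ is removed. We solve this by placing $I$ and $S$ in a single module, so that neither occurs without the other.

Define
$$E=J\otimes C^{\mathrm{op}},\qquad L=I\otimes S,\qquad M_\sigma=P_\sigma\otimes C^{\mathrm{op}},\qquad R=O.$$
Here $S$ is viewed as a right $C^{\mathrm{op}}$-module, and the $J$–$C$-bimodule $O$ as a left $E$-module. All these objects are based.

For a right $J$-module $N$ and a left $C$-module $N'$,
$$\operatorname{Tor}_i^E(N\otimes N',R)\cong\operatorname{Tor}_i^C(N\otimes_JO,N').\tag{6}$$
To prove this, take projective resolutions $\widetilde N\to N$ and $\widetilde N'\to N'$. The left side is the homology of
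$$(\widetilde N\otimes\widetilde N')\otimes_EO=\widetilde N\otimes_JO\otimes_C\widetilde N'.$$
Since $O$ is projective over $J$, this complex is quasi-isomorphic to $N\otimes_JO\otimes_C\widetilde N'$, which computes the right side.

Each $M_\sigma$ is projective as a left $E$-module. So the sequences in (a) that do not contain $R$ are Tor-independent, with products
$$M_w=P_w\otimes C^{\mathrm{op}},\qquad L\otimes_EM_w=(I\otimes_JP_w)\otimes S.$$

Apply (6) with $N=P_w$ and $N'=C$. The higher Tor groups of $M_w$ with $R$ vanish, and $M_w\otimes_ER=P_w\otimes_JO$.

Apply (6) with $N=I\otimes_JP_w$ and $N'=S$. By (5),
$$\operatorname{Tor}_i^E(L\otimes_EM_w,R)=\operatorname{Tor}_i^C(kU_w,S).$$
Together with (3), this proves (a) and (b).

Each dimension in (c) counts paths labelled $w$ in the finite graph $\mathcal G$, with weights depending only on their endpoints. The resulting series are rational, which proves (c).

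Finally, by Lemma 4.2(2), the paths labelled $w$ with given endpoints inject into $U_{w'ww''}$, for words $w',w''$ depending only on those endpoints. Also $|U_w|=O(|\Omega_w|^2)=O(|\Xi_w|^4)$. This is polynomially bounded in the logarithmic-space case, which proves (d). ∎

## 5. Proofs of the main results

For a language $\mathcal L$ as in Theorem 4.1, the *basic network* is
$$k\xrightarrow{\ L\ }E\xrightarrow{\ R\ }k,$$
with a loop $M_\sigma$ at the middle vertex for each $\sigma\in\Sigma$. It is admissible by (a). By Proposition 2.2, (b) and (c), it gives a Koszul set with
$$h_A(t)=(\text{a rational function})+\sum_{w\in\mathcal L}t^{|w|+2}.\tag{7}$$

In the other networks below, derived products split as tensor products over $k$. Their admissibility therefore follows from (a) and the Künneth formula.

### Proof of Theorem A

The implication (1)⇒(2) is immediate.

**(3)⇒(1).** The space bound gives an integer $c\ge2$ with $|a_n|\le c^n$ for $n\ge1$. After adding the rational series $\sum c^nt^n$, we may assume $0\le a_n\le2c^n$ for $n\ge1$. Put $m=2c^3$, so that $a_{n+2}\le m^n$ for $n\ge1$.

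Let $\Sigma=\{0,\dots,m-1\}$. Let $\mathcal L$ consist of the nonempty words $w$ whose value in base $m$ is less than $a_{|w|+2}$. This language is decidable in linear space and has exactly $a_{n+2}$ words of length $n\ge1$. Now apply (7).

**(2)⇒(3).** The dimension of $\mathcal A(k,X,r)_n$ is the number of connected components of an undirected graph on $X^n$. Two words are joined if one is obtained from the other by applying $r$ at adjacent positions. This graph has $2^{O(n)}$ vertices, and adjacency can be tested in space $O(n)$.

By Reingold's theorem [Re], connectivity between two vertices of an undirected graph is decidable in deterministic space logarithmic in the size of the graph. We can therefore count, in space $O(n)$, the words that are lexicographically least in their components.

By Fatou's lemma, a rational series in $\mathbb Z[[t]]$ is a quotient of integer polynomials whose denominator has constant term $1$. Its coefficients have $O(n)$ bits and eventually satisfy a fixed integer recurrence. So they too are computable in space $O(n)$, and (3) follows. ∎

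### Proof of Theorem B(1)

Take $\Sigma=\{x\}$ and
$$\mathcal L=\{x^n:n\ge1,\ n+2\text{ is a power of }2\}.$$
This language is decidable in logarithmic space. The basic network has boundedly many paths of each length, so $A$ has polynomial growth by (d). Equation (7) gives the stated Hilbert series.

The series $\sum_jt^{2^j}$ is not rational, since it has infinitely many nonzero coefficients separated by arbitrarily long gaps. This already disproves the conjecture.

Mahler proved that this series satisfies no algebraic differential equation [Ma2]. Adding a rational function preserves that property. ∎

### Proof of Theorem B(2)

Use the same language, and identify the two end vertices of the basic network. Let $\mu,\lambda,\nu$ be the series $\sum_\pi(\dim N_\pi)t^{|\pi|}$ over the paths of positive length with products $M_w$, $L\otimes_EM_w$, and $M_w\otimes_ER$, respectively. They have nonnegative coefficients and converge for $|t|<1$ by (d). Put $g(t)=\sum_{j\ge2}t^{2^j}$.

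Cutting each path at its visits to the vertex $k$ gives
$$h_A(t)=\frac{t}{1-t}+\mu(t)+\frac{(1+\nu(t))(1+\lambda(t))}{1-g(t)}.$$
The radius of convergence is therefore the unique $\rho\in(0,1)$ with $g(\rho)=1$. The growth rate exists by submultiplicativity and equals $1/\rho$.

Mahler proved that $\sum_{j\ge0}\rho^{2^j}$ is transcendental for every algebraic $\rho$ with $0<|\rho|<1$ [Ma1]. Here that sum equals $1+\rho+\rho^2$. Hence $\rho$ is transcendental. ∎

### Proof of Theorem B(3)

For rational $\alpha\in(0,1)$, take
$$\mathcal L=\{x^{\lfloor m^{1/\alpha}\rfloor}:m\ge1\}.$$
For $\alpha=\log2/\log3$, take the words $x^n$ with $n\ge1$ for which $n$ has no digit $2$ in base $3$. In both cases $\mathcal L$ is decidable in logarithmic space and has $\Theta(n^\alpha)$ words of length at most $n$.

By (d), there is an integer $d\ge1$ such that each dimension in (c), summed over $|w|\le n$, is $O(n^d)$.

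Replace the first vertex of the basic network by a directed line of $N_1$ vertices, and the last by a directed line of $N_2$ vertices. Give each of these vertices one loop. All new algebras and bimodules are $k$. The arrow $L$ leaves the end of the first line, and $R$ enters the beginning of the second.

The $i$-th line has $\Theta(n^{N_i})$ paths of length at most $n$. This remains true if we require the path to end at the last vertex, or to start at the first.

The paths using both $L$ and $R$ therefore contribute $\Theta(n^{N_1+N_2+\alpha})$ to $\sum_{j\le n}\dim A_j$. For the upper bound, allow each of their three pieces to have length at most $n$. For the lower bound, restrict each piece to length at most $(n-2)/3$.

All other paths contribute $O(n^{\max(N_1,N_2)+d})$. So $\operatorname{GKdim}A=N_1+N_2+\alpha$ whenever $N_1,N_2\ge d$. ∎

### Proof of Theorem B(4)

Apply Theorem 4.1 to the logarithmic-space language
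$$\mathcal L=\{x^iyx^j:0\le i\le j\}.$$
Let $B=R\otimes L$, an $E$-bimodule. A derived product of copies of $M_x,M_y,B$ splits over $k$ at each occurrence of $B$. Every such sequence is therefore Tor-independent.

Take a network with two vertices, each carrying $E\otimes E$, and the following arrows:

- at each vertex, a loop labelled $x$ with bimodule $M_x\otimes M_x$;
- from the first vertex to the second, an arrow labelled $y$ with bimodule $B\otimes M_y$;
- from the second vertex to the first, an arrow labelled $y$ with bimodule $M_y\otimes B$.

The network is admissible by the Künneth formula. A path $\pi$ is determined by its starting vertex and its label
$$x^{i_0}yx^{i_1}y\cdots yx^{i_m}.$$
The space $N_\pi$ is the tensor product over $k$ of two products over $E$. In one of them the odd-numbered letters $y$ are read as $B$, and in the other the even-numbered letters are.

Split both products at the occurrences of $B$. We get one factor
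$$L\otimes_EM_{x^{i_j}yx^{i_{j+1}}}\otimes_ER$$
for each $1\le j\le m-2$, and at most four end factors of the types in (c). By (b), $N_\pi=0$ unless
$$i_1\le i_2\le\cdots\le i_{m-1}.\tag{8}$$
By (b) and (d), $\dim N_\pi$ is bounded by a fixed polynomial in $|\pi|$.

Let $p(n)$ be the partition function. A label of length $n$ that contains $y$ and satisfies (8) is determined by $i_0$, $i_m$, and the partition with parts $i_1+1,\dots,i_{m-1}+1$. Thus $\dim A_n\le n^{O(1)}p(n)$ for $n\ge2$.

Conversely, for $n\ge2$, each partition of $n-1$ gives a label satisfying (8) with $m\ge2$ and $i_0=i_m=0$. Its end factors are
$$R,\qquad M_{yx^{i_1}}\otimes_ER,\qquad L\otimes_EM_{x^{i_{m-1}}y},\qquad L.$$
These are nonzero by (b), since $yx^i$ and $x^iyx^i$ belong to $\mathcal L$ for all $i$. Hence
$$p(n-1)\le\dim A_n\le n^{O(1)}p(n).$$
The Hardy–Ramanujan estimate $\log p(n)\sim\pi\sqrt{2n/3}$ completes the proof. ∎

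### Proof of Corollary C

Let $A$ be the algebra of Theorem B(1). Define a nonsymmetric operad by $\mathcal P(n+1)=A_n$, with unit $1\in A_0$. For $a,b$ of positive degree, set
$$a\circ_1b=ab,\qquad a\circ_ib=0\quad(i>1).$$
It is generated by the finite-dimensional space $\mathcal P(2)=A_1$.

The bar complex of $\mathcal P$ is spanned by planar trees with vertices labelled by homogeneous elements of $A_+$. Its differential contracts only edges attached to first inputs. So it is a direct sum of tensor products of homogeneous components of the bar complex of $A$, with one factor for each maximal string of vertices joined by such edges.

Since $A$ is Koszul, the homology is concentrated on trees whose vertices are all binary. Thus $\mathcal P$ is Koszul, and so is its symmetrization; see [LV] for the bar criterion. The exponential generating series of the symmetrization is $t\,h_A(t)$, which is not differentially algebraic. ∎
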